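\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Existence and Rigidity of Infinite Ideal Polyhedra with Arbitrarily Many Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Rivin asked for an extension of his characterization of convex ideal polyhedra in hyperbolic 3-space to polyhedra with infinitely many vertices. We answer the existence and the uniqueness question for cellular decompositions of an arbitrary planar surface, assuming only that the exterior dihedral angles are bounded away from zero. A polyhedron exists if and only if Rivin's conditions hold. It is unique if and only if every map of finite energy from its vertex set to the plane has total signed area zero. The latter condition is purely combinatorial. As a special case, we obtain a necessary and sufficient condition for the rigidity of an infinite circle packing.
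\end{abstract}
\tableofcontents

\section{Introduction}
\setcounter{theorem}{-1}
This paper determines when an infinite ideal polyhedron with prescribed dihedral angles exists in hyperbolic 3-space, and when it is unique, with no restriction on its ends.

The finite version of the problem goes back to Steiner's question of which polyhedra can be inscribed in a sphere. Andreev \cite{An} treated non-obtuse dihedral angles, Thurston \cite{Th} recast his theorem in terms of circles, and Rivin \cite{Ri} found the general answer.

Let $\D=(V,E,F)$ be a locally finite cellular decomposition of a connected open set $S\subset\mathbb S^2$. We always assume that $\D$ is \emph{regular}: its graph is simple, all degrees are at least three, each face is bounded by a simple cycle, and two closed faces meet in an edge, in a vertex, or not at all. The polyhedra below are dual to $\D$, so $V$ labels their faces and $F$ labels their ideal vertices. For $\theta\in(0,\pi)^E$, consider the following conditions.
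\begin{itemize}
\item[(C1)] $\sum_{e\in\gamma}\theta_e=2\pi$ if $\gamma$ is the boundary of a face.
\item[(C2)] $\sum_{e\in\gamma}\theta_e>2\pi$ for every other simple cycle $\gamma$.
\end{itemize}

\begin{theorem}[Rivin \cite{Ri}]\label{rivin}
Let $S=\mathbb S^2$. There is a convex ideal polyhedron dual to $\D$ with exterior dihedral angles $\theta$ if and only if \textup{(C1)} and \textup{(C2)} hold. It is unique up to isometry.
\end{theorem}

Rivin asked what becomes of this theorem when $\D$ is infinite. Ge, Hua, Yu and Zhou \cite{GHYZ} obtained sufficient conditions for existence by a combinatorial Ricci flow. For decompositions with one end and $\inf\theta>0$, Ge, Yu and Zhou \cite{GYZ} showed that (C1) and (C2) suffice. They proved uniqueness when the vertices accumulate at a single point, assuming bounded degree and a uniform version of (C2). They also proved uniqueness among polyhedra whose vertices accumulate on a round circle. Related rigidity theorems are due to B\"ucking \cite{Bu}. For the intrinsic metric in place of the angles, see Luo, Luo and Rao \cite{LLR}.

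Here $S$ is arbitrary. It may have uncountably many ends, and the degrees may be unbounded. Let $F(v)$ denote the cyclically ordered set of faces incident to $v$. An \emph{infinite ideal polyhedron} (IIP) for $(\D,\theta)$ is the convex hull of points $p_f\in\partial\mathbb H^3$, $f\in F$, with two properties. For each $v$, the points $p_f$ with $f\in F(v)$ are exactly the vertices of a face, in this cyclic order. The faces of adjacent $v,w$ meet at the exterior dihedral angle $\theta_{vw}$. The set of accumulation points of the $p_f$ is the \emph{limit set}. We prescribe nothing about it.

\begin{theorem}[Existence of IIP]\label{main-existence}
Suppose that $\D$ is infinite and $\inf\theta>0$. There is an IIP for $(\D,\theta)$ if and only if \textup{(C1)} and \textup{(C2)} hold.
\end{theorem}

Our main result concerns uniqueness. Let $f_1,\dots,f_k,f_{k+1}=f_1$ be the faces around $v$ in counterclockwise order. For $X,Y\colon F\to\R$, put
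\[
\var_vX=\sum_{j=1}^k|X(f_{j+1})-X(f_j)|,\qquad
A_v(X,Y)=\frac12\sum_{j=1}^k\big(X(f_j)Y(f_{j+1})-X(f_{j+1})Y(f_j)\big).
\]
Thus $A_v(X,Y)$ is the signed area of the polygon traced by $(X,Y)$ around $v$. We say that $X$ has \emph{finite energy} if $\sum_v(\var_vX)^2<\infty$. If $X$ and $Y$ have finite energy, then the series
\[
\A(X,Y)=\sum_{v\in V}A_v(X,Y)
\]
converges absolutely.

\begin{definition}
The decomposition $\D$ has \emph{negligible ends} if $\A(X,Y)=0$ for all $X,Y$ of finite energy.
\end{definition}

\begin{theorem}[Rigidity of IIP]\label{main-rigidity}
Suppose that $\D$ is infinite, $\inf\theta>0$, and \textup{(C1)} and \textup{(C2)} hold. The IIP for $(\D,\theta)$ is unique up to isometry if and only if $\D$ has negligible ends. In particular, uniqueness does not depend on $\theta$.
\end{theorem}

This is a discrete counterpart of the theorem of Ahlfors and Beurling \cite{AB} on the plane domains all of whose conformal embeddings are M\"obius transformations. The following consequences are easy to apply. A \emph{core} of $\D$ is a finite union $K$ of closed faces with connected interior, such that no component of $\mathbb S^2\setminus K$ is a face. These components are the \emph{holes} of $K$.

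\begin{corollary}\label{criteria}
Under the assumptions of Theorem \ref{main-rigidity}, the following hold.
\begin{itemize}
\item[(1)] If the limit set of one IIP has one-dimensional Hausdorff measure zero, then the IIP is unique.
\item[(2)] If $\D$ is exhausted by cores whose holes are bounded by pairwise disjoint cycles with at most $m$ edges, for a fixed $m$, then the IIP is unique.
\item[(3)] If the IIP is unique, then its limit set has area zero.
\end{itemize}
\end{corollary}

Right angles give a statement about circle packings. Let $\T$ be a locally finite simplicial triangulation of $S$. A \emph{circle packing} of $\T$ is a family of disjoint open round discs, indexed by the vertices, such that adjacent discs are tangent and the three discs of each positively oriented triangle bound, on their left, an interstice that meets no disc. The \emph{incidence decomposition} $I(\T)$ joins each triangle to its three vertices. It has one quadrilateral face for each edge of $\T$.

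\begin{theorem}[Rigidity of circle packings]\label{packing}
The circle packing of an infinite triangulation $\T$ is unique up to M\"obius transformations if and only if $I(\T)$ has negligible ends.
\end{theorem}

Rigidity was proved by Rodin and Sullivan \cite{RS} for the hexagonal packing, and by Schramm \cite{S91} when the carrier has countable complement. He \cite{He} treated overlapping discs. He and Schramm gave a combinatorial type criterion for one end \cite{HS95}, and proved uniqueness among packings of circle domains under countability or length assumptions \cite{HS93,HS94}. We know of no earlier necessary and sufficient condition for arbitrary ends.

We work throughout with ideal circle patterns. The sufficiency in Theorem \ref{main-rigidity} comes from an area inequality (Lemma \ref{area}): if two patterns have the same angles, then their difference encloses nonnegative signed area. It was suggested by the classical area theorem and by the fixed point index of \cite{HS93}, whose integral over all translations is such an area. For the necessity, we close up a core to a finite polyhedron in a way that is adapted to a given function. If the IIP is unique, then all these finite polyhedra have the same limit, and we can transfer functions from one to another (Lemma \ref{transfer}). The use of one weight for each disc follows the vertex and transboundary extremal lengths of \cite{HS95,S95}.

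We do not treat the case $\inf\theta=0$, in which the combinatorial type criterion is known to fail \cite{GYZ}. We also leave open the following converse of Corollary \ref{criteria}(3), whose classical analogue is in \cite{AB}.

\begin{conj}
Under the assumptions of Theorem \ref{main-rigidity}, if every IIP for $(\D,\theta)$ has a limit set of area zero, then the IIP is unique.
\end{conj}

Section \ref{Sec:2} contains the definitions, the area inequality and the transfer lemma. In Section \ref{Sec:3} we prove existence and rigidity for infinite ideal circle patterns. In Section \ref{Sec:4} we deduce the results stated above.

\section{Definitions and preliminaries}\label{Sec:2}

In this section $\D$ may be finite or infinite. We fix $\varepsilon\in(0,\pi/2]$ with $\theta\ge\varepsilon$. The letter $C$ denotes constants that depend only on $\varepsilon$.

\subsection{Ideal circle patterns}

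All discs are open and round. If two circles cross, the \emph{angle} between their discs $D,D'$ is the angle at the corners of the crescent $D'\setminus D$. It is $\pi$ minus the angle of the lens $D\cap D'$.

\begin{definition}\label{pattern}
An \emph{ideal circle pattern} $\PP$ of $(\D,\theta)$, or simply a \emph{pattern}, consists of points $p_f$, $f\in F$, and discs $D_v$, $v\in V$, in $\widehat{\mathbb C}$ such that:
\begin{itemize}
\item[(i)] the points $p_f$ with $f\in F(v)$, called the \emph{points of $v$}, are distinct and lie on $\partial D_v$ in counterclockwise order;
\item[(ii)] all other points $p_f$ lie outside $\overline{D_v}$;
\item[(iii)] the angle between $D_v$ and $D_w$ is $\theta_{vw}$ for each edge $vw$.
\end{itemize}
\end{definition}

For an edge $vw$, the set $\partial D_v\cap D_w$ is the open arc between two consecutive points of $v$. Hence $\partial D_v$ is covered by the points of $v$ and the discs of its neighbours.

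Fix a face $f_\infty$, let $V_\infty$ be its set of vertices, and put $V^\circ=V\setminus V_\infty$. A pattern is \emph{normalized} if $p_{f_\infty}=\infty$. The discs of $V_\infty$ are then half-planes, to which we give the radius $\infty$. The complement of their union in $\mathbb C$ is a compact convex polygon $\Pi$. Its exterior angles are the $\theta_e$ with $e\subset\partial f_\infty$, and it contains all the finite points. Since $f_\infty$ is arbitrary, every $p_f$ is isolated. Therefore the limit set misses every closed disc $\overline{D_v}$.

For $v\in V^\circ$, let $z_v$ and $r_v$ be the center and radius of $D_v$, and let $Q_v\subset\Pi$ be the convex hull of the points of $v$. These polygons have disjoint interiors, since any two are separated by the radical axis of their circles. For $e=vw$, let $2\varphi_{ve}$ be the central angle of the arc $\partial D_v\cap D_w$. With the convention $\varphi_{we}=0$ for $w\in V_\infty$, we have
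\begin{equation}\label{angles}
\sum_{e\ni v}\varphi_{ve}=\pi,\qquad \varphi_{ve}+\varphi_{we}=\pi-\theta_e .
\end{equation}

A finite pattern is the family of circles bounding the face planes of a convex ideal polyhedron. We use the following standard fact.
\begin{itemize}
\item[(V)] In a finite pattern, if $x$ is not one of the points $p_f$, then the vertices whose discs contain $x$ span a nonempty connected subgraph.
\end{itemize}
Indeed, in the Klein model these are the faces of a Euclidean polytope that are visible from $x$. They correspond to the vertices of the polar polytope in an open half-space.

\subsection{Geometry of two-circle configurations}

\begin{lemma}\label{lens}
Let $vu$ be an edge and $w\neq v$. If $D_w$ meets the arc $\partial D_v\cap D_u$, then $\partial D_v$ and $\partial D_w$ cross, and the angle between $D_v$ and $D_w$ is at least $\theta_{vu}$.
\end{lemma}

\begin{proof}
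The set $\partial D_v\cap D_w$ contains no point of $v$, so it is a subarc of $\partial D_v\cap D_u$. Send to $\infty$ a point of $v$ that is not an end of the latter arc, and make $D_v$ the lower half-plane. The parts of $D_u$ and $D_w$ above the real axis are circular segments, and the base of the second lies in the base of the first. Their base angles are $\theta_{vu}$ and the angle between $D_v$ and $D_w$. If the second angle were smaller, then the upper arc of $\partial D_w$ would lie in $D_u$, except possibly for its two ends. But this closed arc carries all the points of $w$, and there are at least three.
\end{proof}

Consequently, two different discs of a pattern are either disjoint or cross at an angle at least $\varepsilon$.

\begin{lemma}\label{overlap}
There is $N=N(\varepsilon)$ such that, in a normalized pattern, every ball of radius $s$ meets at most $N$ discs of radius at least $s$. In particular, every point lies in at most $N$ discs. Moreover,
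\[
\sum_{v\in V^\circ}r_v^2\le C(\diam\Pi)^2 .
\]
\end{lemma}

\begin{proof}
Take finitely many such discs, and let $D$ be a smallest one. If $D$ is a half-plane, then all of them are, and their normals are at least $\varepsilon$ apart. Otherwise, rescale so that $D$ is the unit disc. The other discs meet the concentric disc $3D$ and do not contain $D$, so their boundaries meet $3D$. The discs and half-planes of radius at least $1$ whose boundaries meet $\overline{3D}$ form a compact space. Two sufficiently close members of this space are nested or cross at an angle less than $\varepsilon$. This bounds the number of discs.

By \eqref{angles}, $\varphi_{ve}\le\pi-\varepsilon$, so $\sin\varphi_{ve}\ge\varphi_{ve}\sin\varepsilon/\pi$. The perimeter of $Q_v$ is therefore at least $2r_v\sin\varepsilon$, which gives $r_v\le C\diam\Pi$. The last assertion follows by comparing areas.
\end{proof}

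\subsection{An area inequality}

Let $\osc_vY$ be the oscillation of $Y$ on $F(v)$. Since
\[
A_v(X,Y)=-\frac12\sum_j\big(Y(f_j)+Y(f_{j+1})\big)\big(X(f_{j+1})-X(f_j)\big)
\]
is unchanged when a constant is added to $Y$, we have
\begin{equation}\label{pairing}
|A_v(X,Y)|\le \var_vX\cdot\osc_vY .
\end{equation}
Each edge contributes opposite terms at its two ends. Hence $\A(X,Y)=0$ if $\D$ is finite, and more generally if $\osc_vY=0$ for all but finitely many $v$.

For a normalized pattern, write $p_f=x(f)+iy(f)$ for $f\ne f_\infty$, and put $x(f_\infty)=y(f_\infty)=0$. By Lemma \ref{overlap}, $x$ and $y$ have finite energy. The terms of $V_\infty$ add up to $-|\Pi|$, where $|\cdot|$ denotes area. Thus
\begin{equation}\label{defect}
\A(x,y)=\sum_{v\in V^\circ}|Q_v|-|\Pi|\le0 .
\end{equation}

\begin{lemma}[Area inequality]\label{area}
Let $\PP,\PP'$ be normalized patterns of the same $(\D,\theta)$, such that corresponding oriented sides of $\Pi$ and $\Pi'$ have the same direction. Then
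\[
\sum_{v\in V^\circ}A_v(x'-x,\,y'-y)\ge0 .
\]
Equality holds only if $\PP'$ is a translate of $\PP$.
\end{lemma}

\begin{proof}
Fix $v\in V^\circ$ and an edge $e$ at $v$. Write $r=r_v$, $\varphi=\varphi_{ve}$, $d=r\sin\varphi$ and $L=r\cos\varphi$, and use primes for $\PP'$. Put $\delta=\varphi'-\varphi$. Let $\psi$ be the angle through which the chord of $e$ turns from $\PP$ to $\PP'$. Computing the signed area from the base point $z_v'-z_v$ gives $A_v(x'-x,y'-y)=\sum_{e\ni v}T_{ve}$, where
\[
T_{ve}=Ld+L'd'-rr'\sin(\varphi+\varphi')\cos\psi .
\]
We use $rr'\sin(\varphi+\varphi')=Ld'+L'd$, $2rr'=r^2+r'^2-(r'-r)^2$, and
\begin{align*}
r^2\sin(\varphi+\varphi')&=2Ld\cos\delta+(r^2-2d^2)\sin\delta,\\
r'^2\sin(\varphi+\varphi')&=2L'd'\cos\delta-(r'^2-2d'^2)\sin\delta .
\end{align*}
These identities give
\begin{equation}\label{split}
T_{ve}=\tfrac12(r'-r)^2\sin(\varphi+\varphi')+\tfrac12(r'^2-r^2)\delta+R_{ve},
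\end{equation}
where
\begin{align*}
R_{ve}={}&(Ld+L'd')(1-\cos\delta)-\tfrac12(r'^2-r^2)(\delta-\sin\delta)\\
&-(d'^2-d^2)\sin\delta+(Ld'+L'd)(1-\cos\psi).
\end{align*}
Every term here is $O\big((r^2+r'^2)(\varphi+\varphi')\big)$. By \eqref{angles} and Lemma \ref{overlap}, all the sums below converge absolutely.

We sum the first two terms of \eqref{split} around $v$. The second sums to zero by \eqref{angles}. The first sums to $(r'_v-r_v)^2a_v$, where $a_v=\frac12\sum_e\sin(\varphi_{ve}+\varphi'_{ve})$. This is the area of a polygon inscribed in the unit circle with central angles $\varphi_{ve}+\varphi'_{ve}$, so $a_v>0$.

We sum the remainders edge by edge. If $e=vw$ with $w\in V_\infty$, then $\delta=\psi=0$ and $R_{ve}=0$. Now let $e=vw$ with $v,w\in V^\circ$. The two ends share $d,d',\psi$ and have opposite values of $\delta$. We name them so that $\delta=\varphi'_{ve}-\varphi_{ve}\ge0$, and we drop the index $e$. Put
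\[
\ell=L_v+L_w=d(\cot\varphi_v+\cot\varphi_w)>0,
\]
and define $\ell'$ likewise. Then $r_v^2-r_w^2=\ell d(\cot\varphi_v-\cot\varphi_w)$, and so
\begin{align*}
R_{ve}+R_{we}={}&(\ell d+\ell'd')(1-\cos\delta)+(\ell d'+\ell'd)(1-\cos\psi)\\
&-\tfrac12(\delta-\sin\delta)\big[\ell'd'(\cot\varphi'_v-\cot\varphi'_w)+\ell d(\cot\varphi_w-\cot\varphi_v)\big].
\end{align*}
If $\delta>0$, then $\varphi'_v,\varphi_w>\delta$ and $\varphi'_w,\varphi_v<\pi-\delta$. Both differences of cotangents are then less than $2\cot\delta$. Therefore
\[
R_{ve}+R_{we}\ge(\ell d+\ell'd')(1-\delta\cot\delta)+(\ell d'+\ell'd)(1-\cos\psi)\ge0,
\]
where $\delta\cot\delta$ is read as $1$ when $\delta=0$. This proves the inequality.

In the case of equality, $r'_v=r_v$ for all $v\in V^\circ$, and $\delta=\psi=0$ on all the edges considered. Every side of every $Q_v$ is then the same vector in both patterns. These sides connect all the finite points, so $p'_f-p_f$ is constant.
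\end{proof}

\subsection{A transfer lemma for finite patterns}

The next lemma moves a function between two finite patterns whose large discs nearly agree. We write $\|\cdot\|$ for the $\ell^2$-norm over the vertices. We use Bojarski's inequality \cite{Bo}: for discs $B_i$ in the plane, numbers $a_i\ge0$ and $\lambda\ge1$,
\begin{equation}\label{bojarski}
\Big\|\sum a_i1_{\lambda B_i}\Big\|_{L^2}\le C_\lambda\Big\|\sum a_i1_{B_i}\Big\|_{L^2}.
\end{equation}

\begin{lemma}[Transfer]\label{transfer}
Let $\PP,\PP'$ be normalized patterns of two finite decompositions with the same face $f_\infty$ and with all angles at least $\varepsilon$. Let $W$ be a set of common vertices, each having the same incident faces in both decompositions. Let $F_0$ be a nonempty set of common faces, and let $t,r_0>0$. Assume the following.
\begin{itemize}
\item[(a)] In both patterns, the discs of $W$ have radius at least $t$, and all other discs have radius at most $t$.
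\item[(b)] $|p_f-p'_f|\le t$ for each face $f\ne f_\infty$ incident to $W$.
\item[(c)] Each vertex $v$ of a face in $F_0$ belongs to $W$ and has $r'_v\ge r_0$.
\item[(d)] If $f$ is incident to a vertex of $\PP'$ outside $W$, then $p'_f$ is at distance more than $6t$ from every disc of $\PP$ of radius at least $r_0$.
\end{itemize}
Then for every function $Y$ on the faces of the first decomposition there is a function $Y'$ on the faces of the second, with $Y'=Y$ on $F_0$ and $\|\osc Y'\|\le C\|\osc Y\|$.
\end{lemma}

\begin{proof}
Put $\rho(u)=\osc_uY$, and call the vertices outside $W$ \emph{small}. The letter $u$ always denotes a vertex of $\PP$. A \emph{chain} in $\PP'$ is a sequence $a_0,v_1,a_1,\dots,v_k,a_k$, with distinct vertices $v_i$ and with $a_{i-1},a_i\in F(v_i)$. We shall find weights $\rho'\ge0$ on the vertices of $\PP'$, with $\|\rho'\|\le C\|\rho\|$, such that
\begin{equation}\label{chain}
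|Y(a_0)-Y(a_k)|\le\sum_{i=1}^k\rho'(v_i)\qquad\text{whenever }a_0,a_k\in F_0 .
\end{equation}
Let $d'(f,g)$ be the least total weight of a chain from $f$ to $g$. Then
\[
Y'(g)=\min_{f\in F_0}\big(Y(f)+d'(f,g)\big)
\]
equals $Y$ on $F_0$ and satisfies $\osc_vY'\le\rho'(v)$, as required.

\emph{Step I: the weights.} For $\xi\in\mathbb C$, let $\sigma(\xi)^2$ be the sum of $\rho(u)^2$ over the small $u$ for which $D_u$ meets $B(\xi,9t)$. Let $W_1=\{u\in W:r_u<r_0\}$. Define
\begin{align*}
\rho_1(v)&=\begin{cases}r'_v\,\sigma(z'_v)/t,& v\text{ small},\\ \sup\{\sigma(\xi):\xi\in\overline{D'_v}\},& v\in W,\end{cases}\\
\rho_2(v)&=r'_v\sum\big\{\rho(u)/r_u:\ u\in W_1,\ D'_v\subset12D_u\big\},\\
\rho_3(v)&=\max\big\{\rho(u):\ u\in W_1,\ r_u\le r'_v,\ \dist(D_u,D'_v)\le8r_u\big\}.
\end{align*}
A weight is zero if the set in its definition is empty. We estimate the norms with Lemma \ref{overlap}.

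For a fixed small $u$, the small discs of $\PP'$ within $9t$ of $D_u$ satisfy $\sum r_v'^2\le Ct^2$, and at most $C$ discs of $W$ are that close. Hence $\|\rho_1\|\le C\|\rho\|$. Each $u$ enters the definition of $\rho_3(v)$ for at most $C$ vertices $v$, so $\|\rho_3\|\le C\|\rho\|$. Finally, by the bounded overlap of both patterns and \eqref{bojarski},
\[
\|\rho_2\|^2\le C\int\Big(\sum_{u\in W_1}\frac{\rho(u)}{r_u}1_{12D_u}\Big)^2
\le C\int\Big(\sum_{u\in W_1}\frac{\rho(u)}{r_u}1_{D_u}\Big)^2\le C\|\rho\|^2 .
\]
We take $\rho'=C(\rho1_W+\rho_1+\rho_2+\rho_3)$ with $C$ large.

\emph{Step II: random paths.} Fix a chain as in \eqref{chain}. By (c), $v_1,v_k\in W$. A \emph{run} is a maximal block $v_{i+1},\dots,v_j$ of small vertices. Consecutive points among $p'_{a_i},\dots,p'_{a_j}$ are at most $2t$ apart. Select points $b_0=p'_{a_i},b_1,\dots,b_m=p'_{a_j}$ from this list, where $b_{l+1}$ is the first later point at distance at least $t$ from $b_l$, or the last point if there is none. Then $|b_{l+1}-b_l|\le3t$.

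Choose balls $B_l\subset B(b_l,3t)$ of radius $t$, with $B_0\subset D_{v_i}$ and $B_m\subset D_{v_{j+1}}$. This is possible by (a) and (b). Pick independent uniform points in the $B_l$, and join consecutive ones by segments. The $l$-th segment lies in $B(b_l,6t)$.

This segment meets a given disc of radius $r\le t$ with probability at most $Cr/t$. To see this, parametrize it affinely by $[0,1]$. At each time, the density of its position is at most $4/(\pi t^2)$. If it meets the disc, then it spends time at least $r/(12t)$ in the concentric disc of radius $2r$. By Cauchy--Schwarz and Lemma \ref{overlap}, the expected sum of $\rho(u)$ over the small discs that it meets is therefore at most $C\sigma(\xi)$, for every $\xi$ within $3t$ of $b_l$.

If $l<m-1$, then the discs of the run between $b_l$ and $b_{l+1}$ have total radius at least $t/2$, and their centers are within $3t$ of $b_l$. Their $\rho_1$-weights thus bound this expectation, up to a factor $C$. For $l=m-1$ it is bounded by $C\rho_1(v_{j+1})$, since $b_m\in\partial D'_{v_{j+1}}$.

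Do this for every run. Let $U$ consist of the vertices of the chain that lie in $W$, together with all $u$ such that $D_u$ meets one of the paths. Almost surely the paths avoid the points of $\PP$. By (V), any two members of $U$ are then joined by a sequence in $U$ whose consecutive members share a face. Hence $|Y(a_0)-Y(a_k)|\le\sum_{u\in U}\rho(u)$. Taking expectations, we get
\begin{equation}\label{expect}
|Y(a_0)-Y(a_k)|\le\sum_{v_i\in W}\rho(v_i)+C\sum_{i}\rho_1(v_i)+\sum_{u\in W^*}\rho(u).
\end{equation}
Here $W^*$ is the set of $u\in W$ such that $D_u$ is within $6t$ of a point $p'_{a_{i-1}}$ or $p'_{a_i}$ with $v_i$ small.

\emph{Step III: large discs near the chain.} Let $u\in W^*$, and fix such a small $v_i$. By (d), $t\le r_u<r_0$. Consider the maximal block of the chain that contains $v_i$ and whose discs have radius at most $r_u$. By (c), it contains neither $v_1$ nor $v_k$. Let $\lambda$ be the sum of its radii.

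If $\lambda\ge r_u$, then a sub-block containing $v_i$ has total radius between $r_u$ and $2r_u$. Its discs lie in $12D_u$. So the terms belonging to $u$ in $\sum_j\rho_2(v_j)$ add up to at least $\rho(u)$.

If $\lambda<r_u$, consider the two vertices of the chain next to the block, and charge $u$ to the one with the smaller radius, say $w$. The disc $D_u$ is within $6t+2\lambda\le8\max(t,\lambda)\le8r_u$ of the point that $w$ shares with the block. Thus $\rho(u)\le\rho_3(w)$. The block is determined by $w$ and by the side of $w$ on which it lies, because it extends up to the next disc of radius at least $r'_w$. All $u$ charged to $w$ from this side have $r_u\ge\max(t,\lambda)$ and meet one closed ball of radius $8\max(t,\lambda)$. By Lemma \ref{overlap}, there are at most $C$ of them.

The last sum in \eqref{expect} is therefore at most $C\sum_i(\rho_2+\rho_3)(v_i)$, which proves \eqref{chain}.
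\end{proof}

\section{Existence and rigidity of infinite ideal circle patterns}\label{Sec:3}

In this section $\D$ is infinite, $\theta\ge\varepsilon$, and (C1) and (C2) hold. We call $\sum_{e\in\gamma}\theta_e$ the \emph{length} of a path or cycle $\gamma$.

\subsection{Closing up a core}

Every finite subcomplex lies in a core. The graph of a core is $2$-connected, so each hole is bounded by a simple cycle.

\begin{lemma}\label{closing}
Let $K$ be a core, $X\colon F\to\R$, and $\tau>0$. Then $K$, with its angles, extends to a finite regular decomposition of $\mathbb S^2$ with angles in $[\varepsilon/2,\pi)$ that satisfies \textup{(C1)} and \textup{(C2)}. The extension can be chosen so that the restriction of $X$ to the faces of $K$ extends to a function $\hat X$ with
\[
\var_v\hat X\le\var_vX\quad\text{for }v\in K,\qquad \sum_{v\notin K}(\var_v\hat X)^2\le\tau .
\]
\end{lemma}

\begin{proof}
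\emph{Part I: the construction.} Consider a hole with boundary cycle $v_1,\dots,v_m$. Let $e_i=v_iv_{i+1}$, and let $t_i$ be the value of $X$ on the face of $K$ containing $e_i$. Place in the hole a cycle $Z$ with $mM$ edges, where $M$ is large, divided by vertices $z_1,\dots,z_m$ into paths of $M$ edges. Join $v_i$ to every vertex of the path from $z_{i-1}$ to $z_i$. This triangulates the annulus between the two cycles, and $e_i$ lies in the triangle $v_iv_{i+1}z_i$.

Define $h$ on $Z$ by $h(z_i)=t_i$ and linear interpolation. Along each edge of $Z$ it changes by at most $\eta=\max_i|t_i-t_{i-1}|/M$. Triangulate the inside of $Z$ by repeatedly cutting off, with a diagonal, a corner at which $h$ is largest. Both neighbours of such a corner have values at most $\eta$ below the maximum, so $h$ changes by at most $\eta$ along every diagonal. During this process a vertex of $Z$ acquires successive neighbours on each of its two sides, and on each side their values do not increase.

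We have obtained a simplicial triangulation $\T_0$ of the hole, in which the only edges between the $v_i$ are the $e_i$. Put a new vertex in each triangle, called a \emph{center}, and join it to the three corners. Then erase all edges of $\T_0$ except the $e_i$. The new faces correspond to the edges of $\T_0$. Each $e_i$ gives a triangle, and every other edge gives a quadrilateral. Join the center of $v_iv_{i+1}z_i$ to $v_i$ and to $v_{i+1}$ with the angle $\pi-\theta_{e_i}/2$, and to $z_i$ with the angle $\theta_{e_i}/2$. Give all other new edges the angle $\pi/2$. Do this in every hole.

\emph{Part II: regularity, \textup{(C1)} and \textup{(C2)}.} Two edges of $\T_0$ share at most one vertex and at most one triangle, and if they share a triangle then they share one of its corners. A new face contains at most one vertex of $K$, except for the triangle on $e_i$. Each edge of $K$ borders at most one hole. It follows that the new decomposition is regular.

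A path of two edges through a center has length $\pi$, except for the path from $v_i$ to $v_{i+1}$, which has length $2\pi-\theta_{e_i}>\pi$. This gives (C1). For (C2), let $\gamma$ be a simple cycle through $k$ centers.
\begin{itemize}
\item If $k\ge3$, then its length exceeds $2\pi$.
\item If $k=2$ and its length is at most $2\pi$, then it consists of two paths of length $\pi$ through centers. The two triangles share an edge of $\T_0$, and $\gamma$ bounds the face of that edge.
\item If $k=1$, then $\gamma$ consists of the exceptional path from $v_i$ to $v_{i+1}$ and a path in $K$. If the latter is $e_i$, then $\gamma$ bounds a face. Otherwise it forms a simple cycle of $\D$ with $e_i$, and $\gamma$ has length at least $4\pi-2\theta_{e_i}>2\pi$.
\item If $k=0$, then (C2) for $\D$ applies, since no hole is a face.
\end{itemize}

\emph{Part III: the function.} Give the face of $e_i$ the value $t_i$. Give the face of an edge $v_iz$, with $z\in Z$, the value $h(z)$. Give the face of an edge $zz'$, with $z,z'\in Z$, the value $\max(h(z),h(z'))$. Around $v_i$, the new values run monotonically from $t_{i-1}$ to $t_i$, so the variation at $v_i$ does not increase. At a center the variation is at most $2\eta$. At a vertex of $Z$ it is at most $5\eta$, by the monotonicity noted in Part I. There are at most $4mM$ new vertices in the hole, so the sum of their squared variations is $O(1/M)$.
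\end{proof}

Fix cores $K_n$ exhausting $\D$. Given $X$, apply Lemma \ref{closing} with $K=K_n$ and $\tau=1/n$. We obtain decompositions $\D_n$ and functions $X_n$, and Theorem \ref{rivin} provides patterns $\PP_n$ of $\D_n$. We call $(\PP_n)$, or any subsequence, a \emph{closing sequence adapted to $X$}. The results of Section \ref{Sec:2} apply to $\PP_n$ with $\varepsilon/2$ in place of $\varepsilon$.

\subsection{The existence of patterns}

\begin{theorem}\label{compact}
After passing to a subsequence and applying M\"obius transformations, the points $p^n_f$ and the discs $D^n_v$ of a closing sequence converge, for all $f\in F$ and $v\in V$, to a pattern of $(\D,\theta)$. Moreover, if $v\in V$ and $g_n$ is a face of $\D_n$ not incident to $v$, then no accumulation point of $p^n_{g_n}$ lies in $\overline{D_v}$.
\end{theorem}

\begin{proof}
Keep three points of one vertex $v_0$ fixed, and pass to a subsequence along which $p^n_f\to p_f$ for every $f\in F$. Call $v$ \emph{good} if $D^n_v$ converges to a disc $D_v$ and the points of $v$ have at least two different limits. If $v$ is good and the two points of an edge $vw$ have different limits, then $w$ is good, because $D^n_w$ is determined by $D^n_v$, these two points and $\theta_{vw}$.

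Let $v$ be good and let $\xi$ be the limit of one of its points. Call an edge a \emph{$\xi$-edge} if exactly one of its two points tends to $\xi$. At a good vertex, the points tending to $\xi$ are consecutive. So $v$ has exactly two $\xi$-edges, and their other ends are good. Following the $\xi$-edges from $v$, we obtain a simple cycle or a bi-infinite path $\Gamma$.

We claim that $\Gamma$ is a cycle of length $2\pi$. Send $\xi$ to $\infty$, so that the limit discs along $\Gamma$ are half-planes. Orient $\Gamma$ so that, for each $w\in\Gamma$, the disc of its successor $u$ contains a terminal ray of the positively oriented line $\partial D_w$. The inner normal then turns by $\theta_{wu}$ from $w$ to $u$, always in the same sense. Let $J_w$ be the half-open arc of directions that it sweeps, including the normal of $w$.

The normal of another vertex $w'\in\Gamma$ cannot lie in $J_w$. It cannot equal the normal of $w$, since overlapping discs of $\PP_n$ make an angle at least $\varepsilon/2$. If it lay in the interior of $J_w$, then for large $n$ the disc $D^n_{w'}$ would meet the arc $\partial D^n_w\cap D^n_u$ and make an angle less than $\theta_{wu}$ with $D^n_w$. This contradicts Lemma \ref{lens}. Thus the arcs $J_w$ are pairwise disjoint. They are consecutive and have length at least $\varepsilon$, which proves the claim.

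By (C2), $\Gamma$ bounds a face $f$. Now suppose that the points of $v$ have at least three different limits. The two $\xi$-edges at $v$ separate $f$ from the other faces at $v$, and these cannot all have the same limit. So $p_f=\xi$, and at every vertex of $f$, the face $f$ is the only one with limit $\xi$. Applying this to every $\xi$, we see that the points of $v$ have distinct limits. If $w$ is a neighbour of $v$, then $w$ is good, and the two faces of $vw$ are the only faces at $w$ with their respective limits. So the points of $w$ also have at least three different limits. Starting from $v_0$, we conclude that every vertex is good and that (i) and (iii) of Definition \ref{pattern} hold.

It remains to prove the last assertion, which includes (ii). An accumulation point of $p^n_{g_n}$ lies in no open limit disc. If it lies in $\overline{D_v}$, it must therefore equal $p_f$ for some $f\in F(v)$. But the discs $D^n_w$ of the vertices of $f$ cover a punctured neighbourhood of $p^n_f$ whose size does not depend on $n$, and $p^n_{g_n}$ lies outside that neighbourhood.
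\end{proof}

\subsection{Negligible ends imply rigidity}

\begin{proposition}\label{sufficient}
Let $\PP$ be a normalized pattern of $(\D,\theta)$ such that $\A(X,x)=\A(X,y)=0$ for every $X$ of finite energy. Then every pattern of $(\D,\theta)$ is a M\"obius image of $\PP$. In particular, this holds if $\D$ has negligible ends.
\end{proposition}

\begin{proof}
Let $\PP'$ be another pattern, and normalize it. The polygons $\Pi$ and $\Pi'$ have the same exterior angles. After a similarity, their corresponding sides have the same direction and $|\Pi'|=|\Pi|$. Since $\A$ is bilinear and antisymmetric, the hypothesis and \eqref{defect} give
\[
\A(x'-x,y'-y)=\A(x',y')\le0 .
\]
The terms of $V_\infty$ on the left add up to minus the signed area of the closed curve traced by $p'-p$ along $\partial\Pi$. That area is $|\Pi|+|\Pi'|-2\mathsf V(\Pi,\Pi')$, where $\mathsf V$ is the mixed area. It is nonpositive by Minkowski's inequality $\mathsf V(\Pi,\Pi')^2\ge|\Pi|\,|\Pi'|$; see \cite{Schn}. Hence
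\[
\sum_{v\in V^\circ}A_v(x'-x,y'-y)\le0 ,
\]
and Lemma \ref{area} shows that $\PP'$ is a translate of $\PP$.
\end{proof}

\subsection{Rigidity implies negligible ends}

\begin{lemma}\label{limit}
Let $X,Y$ have finite energy, and let $(\PP_n)$ be a closing sequence adapted to $X$. Suppose that there are functions $Y'_n$ on the faces of $\D_n$ such that $Y'_n\to Y$ pointwise on $F$ and $\sup_n\|\osc Y'_n\|<\infty$. Then $\A(X,Y)=0$.
\end{lemma}

\begin{proof}
Since $\D_n$ is finite, the sum of $A_v(X_n,Y'_n)$ over its vertices is zero. Let $T\subset V$ be finite. By \eqref{pairing} and Lemma \ref{closing}, for large $n$,
\[
\Big|\sum_{v\in T}A_v(X,Y'_n)\Big|\le\Big(\frac1n+\sum_{v\in V\setminus T}(\var_vX)^2\Big)^{1/2}\|\osc Y'_n\| .
\]
Let $n\to\infty$, and then let $T$ exhaust $V$.
\end{proof}

\begin{proposition}\label{necessary}
If the pattern of $(\D,\theta)$ is unique up to M\"obius transformations, then $\D$ has negligible ends.
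\end{proposition}

\begin{proof}
Let $\PP$ be a normalized pattern. By Theorem \ref{compact} and uniqueness, every closing sequence has a subsequence that converges to $\PP$ after M\"obius transformations. We can also arrange that $p^n_{f_\infty}=\infty$, and then $\Pi_n\to\Pi$. All closing sequences below are chosen in this way.

\emph{Step I: the discs of $\PP$ are dense in the plane.} Take a closing sequence adapted to the coordinate $x$ of $\PP$, and let $Y'_n$ be the second coordinate of $\PP_n$. By Lemma \ref{overlap}, $\|\osc Y'_n\|$ is bounded. Lemma \ref{limit} gives $\A(x,y)=0$. By \eqref{defect}, the polygons $Q_v$ cover $\Pi$ up to a null set, and the half-planes cover its complement.

\emph{Step II: closing sequences have no extra large discs.} Let $t>0$ differ from all radii of $\PP$, and let $W_t=\{v\in V:r_v>t\}$, which is finite. We claim that, in any closing sequence and for large $n$, the discs of radius at least $t$ are exactly those of $W_t$.

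Otherwise, along a subsequence, there are vertices $v_n$ of $\D_n$ with radius at least $t$ that eventually leave every finite subset of $V$. The disc of $v_n$ contains a ball of radius $t$ whose closure meets $\Pi_n$. We may assume that these balls converge. By Step I, the limit ball meets some $D_w$ with $w\in V$. So $D^n_{v_n}$ meets $D^n_w$ for large $n$. By (V) and Lemma \ref{overlap}, the graph distance from $w$ to $v_n$ is then bounded, which is a contradiction.

\emph{Step III: transfer.} Let $X,Y$ have finite energy. Take a closing sequence $(\PP_n)$ adapted to $Y$, with extensions $Y_n$, and a closing sequence $(\PP'_n)$ adapted to $X$. The norms $\|\osc Y_n\|$ are bounded by Lemma \ref{closing}.

Fix a finite nonempty set $F_0\subset F$. Choose $r_0>0$, different from all radii of $\PP$, and smaller than the radii at all vertices of faces in $F_0$. By the last assertion of Theorem \ref{compact}, there is $s>0$ with the following property for large $n$: if $u\in W_{r_0}$, then every finite point of $\PP'_n$ within $s$ of $D_u$ is a point of $u$. Choose $t<\min(r_0,s/12)$, different from all radii of $\PP$, and so small that $W=W_t$ contains every vertex sharing a face with a member of $W_{r_0}$.

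For large $n$, the patterns $\PP_n,\PP'_n$ satisfy the hypotheses of Lemma \ref{transfer}. Indeed, (a) follows from Step II, and (b) and (c) follow from convergence. For (d), the discs of $\PP_n$ of radius at least $r_0$ are those of $W_{r_0}$, by Step II. They converge to the discs of $\PP$, and their points are incident only to vertices of $W$. Hence there are functions $Y'_n$ on the faces of $\PP'_n$ that agree with $Y$ on $F_0$, with $\|\osc Y'_n\|$ bounded independently of $n$ and $F_0$.

Let $F_0$ exhaust $F$ and take a diagonal subsequence. Lemma \ref{limit} gives $\A(X,Y)=0$.
\end{proof}

\section{Ideal hyperbolic polyhedra}\label{Sec:4}

\subsection{Correspondence}

Given a pattern, let $P$ be the convex hull of its points in $\mathbb H^3$. The half-space over $D_v$ is disjoint from $P$, and the limit set misses $\overline{D_v}$. So the plane over $\partial D_v$ meets $P$ exactly in the ideal polygon spanned by the points of $v$. The angle between two adjacent discs is the exterior dihedral angle between the corresponding faces. Thus $P$ is an IIP for $(\D,\theta)$.

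Conversely, the face planes of an IIP bound discs that form a pattern, after a reflection if necessary. Isometry classes of IIP for $(\D,\theta)$ therefore correspond to M\"obius classes of patterns.

\subsection{Ideal polyhedra with arbitrary ends}

\begin{proof}[Proof of Theorem \ref{main-existence}]
If (C1) and (C2) hold, then Theorem \ref{compact} provides a pattern and hence an IIP.

Conversely, suppose that an IIP exists, and let $\gamma$ be a simple cycle of $\D$. The points of the vertices of $\gamma$ span a finite ideal polyhedron. Each vertex of $\gamma$ gives a face of it, and consecutive faces meet at the prescribed angles. By Theorem \ref{rivin}, the length of $\gamma$ is at least $2\pi$. Equality holds exactly when all the corresponding edges share one ideal vertex $p_f$, that is, when $\gamma=\partial f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-rigidity}]
Combine Propositions \ref{sufficient} and \ref{necessary}.
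\end{proof}

\begin{proof}[Proof of Corollary \ref{criteria}]
(1) Normalize the pattern. The projection of the limit set to the $y$-axis is a compact null set. So there are $1$-Lipschitz functions $\chi_k\colon\R\to\R$ that are locally constant near this projection and converge to the identity. The radii $r_v$ tend to zero and the discs accumulate only on the limit set. Hence $\osc_v(\chi_k\circ y)=0$ for all but finitely many $v$, and $\A(X,\chi_k\circ y)=0$ for every $X$ of finite energy. Since $\osc_v(\chi_k\circ y)\le\osc_vy$, dominated convergence and \eqref{pairing} give $\A(X,y)=0$. In the same way $\A(X,x)=0$, and Proposition \ref{sufficient} applies.

(2) Let $X,Y$ have finite energy and let $K$ be one of the cores. In $\sum_{v\in K}A_v(X,Y)$, the edges with both ends among the vertices of $K$ cancel. The remaining edges enter the holes. Those entering the hole with boundary $\gamma$ contribute the signed area of a union of closed curves, whose total length is at most $\sum_{v\in\gamma}(\var_vX+\var_vY)$. Therefore
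\[
\Big|\sum_{v\in K}A_v(X,Y)\Big|\le2m\sum_{v\in\partial K}\big((\var_vX)^2+(\var_vY)^2\big).
\]
The right side tends to zero as $K$ exhausts $\D$, so $\D$ has negligible ends.

(3) By Theorem \ref{main-rigidity} and \eqref{defect}, the polygons $Q_v$ cover $\Pi$ up to a null set. The limit set lies in $\Pi$ and misses all of them.
\end{proof}

\subsection{Circle packings}

\begin{proof}[Proof of Theorem \ref{packing}]
The decomposition $I(\T)$ is regular and bipartite. Since $\T$ is simplicial, every $4$-cycle of $I(\T)$ bounds a face. So $\theta\equiv\pi/2$ satisfies (C1) and (C2). By Propositions \ref{sufficient} and \ref{necessary}, it suffices to identify the packings of $\T$ with the patterns of $(I(\T),\pi/2)$.

Given a packing, take the tangency points as the points $p_f$. For each triangle, add the disc that contains its interstice and whose boundary passes through its three tangency points. This disc is orthogonal to the three discs of the triangle, and the result is a pattern.

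Conversely, consider a pattern. Four discs meet at right angles at each point, so opposite ones are tangent. Suppose that $\xi\in D_v\cap D_w$ for two different vertices $v,w$ of $\T$. Apply (V) to the finite polyhedron spanned by the points of $w$ and of all vertices within distance two of $v$ in $I(\T)$. The neighbours of $v$ cut disjoint lenses out of $D_v$, so $\xi$ lies in the disc of at most one neighbour $u$. The other two neighbours of $u$ have discs tangent to $D_v$, and these do not contain $\xi$. By (V), only the discs of $v$ and $u$ can contain $\xi$, a contradiction. In the same way, a point of the interstice of a triangle $u$ lies in $D_u$ and in no neighbouring disc, hence in no other disc. The discs of the vertices of $\T$ therefore form a packing.
\end{proof}

\end{document}
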